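\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Edges}{\mathcal E}
\newcommand{\Occ}{\mathcal O}
\newcommand{\Cb}{\mathcal C_{\mathrm b}}
\newcommand{\Cw}{\mathcal C_{\mathrm w}}
\newcommand{\KL}{\operatorname{KL}}

\title{A Uniqueness and Ultrametricity Theorem for Lattice Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

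\begin{abstract}
We prove that the site-diluted nearest-neighbor Edwards--Anderson model on $\Z^d$, $d\ge3$, with Gaussian couplings and occupation probability at most $1/2$, has exactly one translation-invariant, spin-flip symmetric metastate at every positive temperature. Its periodic Gibbs measures therefore converge in law along the full sequence of sizes. The limit satisfies the full Ghirlanda--Guerra identities, so its overlaps are ultrametric and are distributed as in a Ruelle cascade. The same holds without dilution for square-summable pair interactions of unbounded range, however fast they decay. The Hamiltonian is not perturbed, and no positive temperature is excluded.
\end{abstract}

\maketitle

\section{Introduction}

Parisi's solution of the Sherrington--Kirkpatrick (SK) model makes two predictions: a formula for the free energy \cite{Parisi}, and an ultrametric organization of the Gibbs measure \cite{MPSTV}. The first was proved by Guerra \cite{Guerra} and Talagrand \cite{Talagrand}. For the second, Panchenko \cite{PanUM} showed that ultrametricity follows from the Ghirlanda--Guerra identities \cite{GG}, which hold when enough multi-spin interactions are present. Aronow and Lopatto \cite{AL} recently obtained these identities for the SK model itself.

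The first prediction now has a counterpart for mean-field models with nonconvex covariance. Ho \cite{Ho} proved a concavity theorem for the Parisi PDE and deduced the free energy of balanced multispecies models. General multispecies and vector models are treated in \cite{CIM,BM,HoConv,CHI}.

This paper concerns the second prediction in finite dimension, the setting in which Edwards and Anderson \cite{EA} introduced spin glass models. A lattice model can be viewed as a nonconvex multispecies model with a single spin in each species.

\begin{definition}[Lattice spin glass]
\label{def:model}
Let $d\ge1$ and $p\in(0,1]$. Let $a:\Z^d\to[0,\infty)$ be even, with $a(0)=0$, $a(x)>0$ when $|x|_1=1$, and $\sum_x a(x)^2<\infty$. For $e=\{x,y\}$ put $a_e=a(x-y)$, and let $\Edges=\{e:a_e>0\}$.

The \emph{disorder} $\omega=(\chi,g)$ consists of independent Bernoulli$(p)$ variables $(\chi_x)_{x\in\Z^d}$ and standard Gaussian variables $(g_e)_{e\in\Edges}$. A site $x$ is \emph{occupied} if $\chi_x=1$ and \emph{vacant} otherwise. For $\sigma\in\Sigma=\{\pm1\}^{\Z^d}$ and finite $B\subset\Z^d$, write $\sigma_B=\prod_{x\in B}\sigma_x$. The formal Hamiltonian is
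\[
 H(\sigma)=\sum_{e\in\Edges}J_e\sigma_e,
 \qquad
 J_{\{x,y\}}=a(x-y)\,\chi_x\chi_y\,g_{\{x,y\}}.
\]
\end{definition}

Our results hold under either of the following hypotheses.
\begin{itemize}
\item[(NN)] \emph{Diluted nearest-neighbor model:} $a(x)=\mathbf 1_{\{|x|_1=1\}}$, $d\ge3$ and $p\le1/2$.
\item[(UR)] \emph{Unbounded range:} $a$ has infinite support, $d\ge1$ and $p=1$.
\end{itemize}
The site percolation threshold satisfies $p_c(\Z^d)<1/2$ for $d\ge3$ \cite{CR}. Hence (NN) includes, in every such dimension, an interval of $p$ for which the occupied sites percolate. Hypothesis (UR) includes power laws, as well as the undiluted Edwards--Anderson model with an arbitrarily weak and rapidly decaying tail.

Fix $\beta\in(0,\infty)$, and identify $\Lambda_L=\{-L,\ldots,L\}^d$ with a torus. Define the model on this torus by evaluating $a$ at the representative of $x-y$ in $\Lambda_L$, and let $\Gamma_L\propto e^{\beta H}$ be its Gibbs measure. Extend the spins and the disorder periodically, setting $g_{\{x,y\}}=0$ if $x-y\notin\Lambda_L$. We denote by $\kappa_{L,\beta}$ the law of $(\omega,\Gamma_L)$.

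Subsequential limits of these laws are the metastates of Aizenman and Wehr \cite{AW} and Newman and Stein \cite{NS}. To define them, call a function on $\Sigma$ \emph{local} if it depends on finitely many spins, and \emph{even} if it is invariant under $\sigma\mapsto-\sigma$. For a probability measure $\Gamma$ on $\Sigma$ and a positive integrable $f$, let $\Gamma[f]=f\,\Gamma/\Gamma(f)$ be the tilted measure. For finite $\Lambda\subset\Z^d$, let $\Edges_\Lambda$ be the set of edges that meet $\Lambda$, and put
\[
 H_\Lambda(\sigma)=\sum_{e\in\Edges_\Lambda}J_e\sigma_e,
 \qquad
 \omega_\Lambda=\bigl((\chi_x)_{x\in\Lambda},(g_e)_{e\in\Edges_\Lambda}\bigr).
\]
The remaining coordinates of $\omega$ are denoted by $\omega^\Lambda$.

\begin{definition}[Metastate]
\label{def:metastate}
A \emph{metastate} at $\beta$ is a translation-invariant law $\kappa$ of a pair $(\omega,\Gamma)$, where $\omega$ is the disorder and $\Gamma$ is a probability measure on $\Sigma$, with the following property. For each finite $\Lambda$ there is, possibly on an extended probability space, a random probability measure $\Gamma^\Lambda$ such that
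\begin{enumerate}
\item $\Gamma^\Lambda$ is invariant under $\sigma\mapsto-\sigma$ and under the flip of any one spin in $\Lambda$;
\item $(\Gamma^\Lambda,\omega^\Lambda)$ is independent of $\omega_\Lambda$;
\item $\Gamma=\Gamma^\Lambda[e^{\beta H_\Lambda}]$.
\end{enumerate}
\end{definition}

\begin{remark}
For finite range, (3) determines $\Gamma^\Lambda$. Condition (1) then says that $\Gamma$ is a spin-flip symmetric Gibbs measure, and (2) is the usual covariance under local changes of the couplings. In general, by (2) and Fubini's theorem, the series $H_\Lambda$ almost surely converges $\Gamma^\Lambda$-almost everywhere and $e^{\beta H_\Lambda}$ is integrable.
\end{remark}

Two basic questions are whether the metastate is unique, and whether its Gibbs measures have Parisi's structure. Franz, M\'ezard, Parisi and Peliti \cite{FMPP} argued for the latter from stability under small perturbations. On the rigorous side, Contucci and Giardin\`a \cite{CG} proved Ghirlanda--Guerra identities that are linear in the link overlap, after averaging over the temperature; see \cite{CMS} for perturbed models. Arguin and Damron \cite{AD} established a form of stochastic stability, and Newman, Read and Stein \cite{NRS} showed that the pure states in a given $\Gamma$ are macroscopically alike.

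The closest work is that of Read \cite{Read}. For short-range mixed multi-spin models and indecomposable metastates, he obtained Poisson--Dirichlet weights when there are countably infinitely many pure states, and ultrametricity when the overlap takes finitely many values. To our knowledge, neither question has been settled at all temperatures for a pair interaction in a regime where a spin glass phase is expected.

We answer both questions under (NN) and under (UR).

\begin{theorem}
\label{thm:unique}
Assume \textup{(NN)} or \textup{(UR)}. For every $\beta\in(0,\infty)$ there is exactly one metastate $\kappa_\beta$. Moreover, $\kappa_{L,\beta}\to\kappa_\beta$ weakly as $L\to\infty$, and $\beta\mapsto\kappa_\beta$ is weakly continuous.
\end{theorem}

In particular, all disorder-averaged products of local correlations, such as $\E\,\Gamma_L(\sigma_0\sigma_x)^2$, converge to continuous functions of $\beta$.

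Let $(\omega,\Gamma)$ have law $\kappa_\beta$, and write $\langle\cdot\rangle$ for the average over independent samples $\sigma^1,\sigma^2,\ldots$ from $\Gamma$. For finite nonempty $A\subset\Z^d$, define the overlap
\[
 Q^A_{l,l'}=\limsup_{r\to\infty}
 \Bigl(\frac1{|\Lambda_r|}\sum_{x\in\Lambda_r}\sigma^l_{A+x}\sigma^{l'}_{A+x}\Bigr)^{\iota},
\]
where $\iota=1$ if $|A|$ is even and $\iota=2$ if $|A|$ is odd. The limit exists almost surely by the ergodic theorem. A single site gives the square of the spin overlap, and an edge gives a link overlap.

A bounded measurable function on $\Sigma^n$ is a \emph{tail function} if it does not change when finitely many of its coordinates are flipped. It is \emph{macroscopic} if it is also invariant under simultaneous translation of its $n$ arguments. Bounded measurable functions of the overlaps are macroscopic. Below, $\sigma^1\sigma^l$ denotes the sitewise product.

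\begin{theorem}
\label{thm:ultra}
Assume \textup{(NN)} or \textup{(UR)}, and let $\beta\in(0,\infty)$. Then $\kappa_\beta$ has the following properties.
\begin{enumerate}
\item For $n\ge2$, every macroscopic $\Phi$ on $\Sigma^n$, and every bounded measurable even $\psi$ on $\Sigma$,
\begin{equation}
\label{eq:GG}
 n\,\E\langle\Phi\,\psi(\sigma^1\sigma^{n+1})\rangle
 =\E\langle\Phi\rangle\,\E\langle\psi(\sigma^1\sigma^2)\rangle
 +\sum_{l=2}^n\E\langle\Phi\,\psi(\sigma^1\sigma^l)\rangle .
\end{equation}
\item For every $A$, almost surely, $Q^A_{1,2}\ge\min(Q^A_{1,3},Q^A_{2,3})$. The array $(Q^A_{l,l'})_{l\ne l'}$ is distributed as the overlap array of the Ruelle probability cascade associated with the law of $Q^A_{1,2}$.
\item For all $A$ and $B$, the support of the law of $(Q^A_{1,2},Q^B_{1,2})$ is totally ordered in the coordinatewise order of $\R^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
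\label{rem:scope}
The results have three limitations. First, they do not decide whether the overlaps are nonconstant at low temperature. They show that if replica symmetry is broken, then it is broken according to Parisi's scheme. Second, the overlaps are those of the infinite-volume measure, and we make no claim about averages over the whole torus. Third, we do not reach the nearest-neighbor model with $p>1/2$, and in particular the undiluted one. The only input missing there is Theorem~\ref{thm:transfer} below.
\end{remark}

The proof has two inputs. The first concerns a single replica.

\begin{proposition}
\label{prop:one}
For any model in Definition~\ref{def:model}, the law of $(\omega,\sigma^1)$ is the same under all metastates at $\beta$, and it is ergodic under translations.
\end{proposition}

As in \cite{Ho}, a concavity property combined with spin symmetry takes the place of convexity of the covariance. Here it is the log-concavity of the law of the disorder given the spins. In mean-field models this property is used in \cite{HoConv,CHI}, and \cite{CHI} credits it to Aronow and Lopatto.

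The second input, which is the main new step, passes from one replica to all of them. For a metastate $\kappa$, a tail function $\Phi$ on $\Sigma^n$, and local functions $f>0$ and $\psi$, define
\begin{equation}
\label{eq:U}
 U(f,\psi)=\E\Bigl[\Gamma[f]^{\otimes n}\bigl(\Phi\,\psi(\sigma^1)\bigr)\Bigm|\omega\Bigr].
\end{equation}
Define $U'$ in the same way from a second metastate $\kappa'$ at $\beta$ and a second tail function $\Phi'$ on $\Sigma^n$, and put $\Delta=U-U'$. This is a function of $\omega$.

\begin{theorem}
\label{thm:transfer}
Assume \textup{(NN)} or \textup{(UR)}. If $\Delta(1,\psi)=0$ almost surely for every local $\psi$, then $\Delta(f,\psi)=0$ almost surely for every local $\psi$ and every positive even local $f$.
\end{theorem}

Thus such an identity for the pair Hamiltonian survives the addition of an arbitrary even local interaction. This replaces the multi-spin perturbations of the mean-field theory. We produce the extra interaction by building a small bipartite model out of sites that the system does not use. That hidden spins can simulate general interactions is well known from Boltzmann machines \cite{LB} and universal spin models \cite{DC}, and strong couplings serve as wires in minor embedding \cite{Choi}. The difficulty here is to find room for the construction without disturbing the surrounding system.

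\subsection*{Organization}
Section~\ref{sec:main} derives Theorems~\ref{thm:unique} and~\ref{thm:ultra} from the two inputs. Section~\ref{sec:hidden} introduces the hidden spins and outlines the proof of Theorem~\ref{thm:transfer}. Section~\ref{sec:prelim} contains two facts about metastates, and Section~\ref{sec:one} proves Proposition~\ref{prop:one}. The percolation argument needed under (NN) is in Section~\ref{sec:routing}. Theorem~\ref{thm:transfer} is proved in Section~\ref{sec:transfer}.

\section{Proof of Theorem~\ref{thm:unique} and Theorem~\ref{thm:ultra}}
\label{sec:main}

\subsection*{Input from the mean-field theory}
Let $(Q_{l,l'})_{l,l'\ge1}$ be a symmetric positive semidefinite random array with unit diagonal, whose law is invariant under finite permutations of the indices. Suppose that, for each $n\ge2$, the conditional law of $Q_{1,n+1}$ given $(Q_{l,l'})_{l,l'\le n}$ is
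\begin{equation}
\label{eq:GGarray}
 \frac1n\Bigl(\zeta+\sum_{l=2}^n\delta_{Q_{1,l}}\Bigr),
\end{equation}
where $\zeta$ is the law of $Q_{1,2}$. Then $Q_{1,2}\ge\min(Q_{1,3},Q_{2,3})$ almost surely, and the off-diagonal entries have the law of the Ruelle cascade array associated with $\zeta$. This is Panchenko's theorem \cite{PanUM}, combined with the Dovbysh--Sudakov representation; see \cite[Chapter~2]{PanBook}.

\subsection*{Proof of Theorem~\ref{thm:unique}}
Let $\kappa$ and $\kappa'$ be metastates at $\beta$, and take $n=1$ and $\Phi=\Phi'=1$. Proposition~\ref{prop:one} gives $\Delta(1,\psi)=0$, so Theorem~\ref{thm:transfer} applies.

Let $h$ be even and local, and put $f=1+\theta h$ with $|\theta|$ small. Since $\Gamma[f](1/f)=1/\Gamma(f)$, the quantity
\[
 U(f,1/f)=\sum_{j\ge0}(-\theta)^j\,\E\bigl[\Gamma(h)^j\bigm|\omega\bigr]
\]
is the same for $\kappa$ and $\kappa'$. Hence the conditional moments of $\Gamma(h)$ agree. By polarization, so do the conditional mixed moments of the bounded variables $\Gamma(\sigma_B)$ with $|B|$ even. These variables determine $\Gamma$, because $\Gamma(\sigma_B)=0$ when $|B|$ is odd. Therefore $\kappa=\kappa'$.

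By Lemma~\ref{lem:existence} below, a metastate $\kappa_\beta$ exists, and uniqueness gives $\kappa_{L_j,\beta_j}\to\kappa_\beta$ whenever $L_j\to\infty$ and $\beta_j\to\beta$. Taking $\beta_j=\beta$ proves convergence. Taking $L_j$ so large that $\kappa_{L_j,\beta_j}$ is within $1/j$ of $\kappa_{\beta_j}$, in a metric for weak convergence, proves continuity. \qed

\subsection*{Proof of Theorem~\ref{thm:ultra}}
Let $\Phi$ be macroscopic, and put $\bar\Phi=\Phi-\E\langle\Phi\rangle$. The law of $(\omega,\sigma^1,\ldots,\sigma^n)$ is translation invariant, so the conditional expectation of $\bar\Phi$ given $(\omega,\sigma^1)$ is an invariant function. It vanishes by the ergodicity in Proposition~\ref{prop:one}. Theorem~\ref{thm:transfer} therefore applies with $\kappa=\kappa'=\kappa_\beta$ and the tail functions $\bar\Phi$ and $0$. For $|B|$ even and every $\theta\in\R$, it gives
\[
 \E\,\Gamma[e^{\theta\sigma_B}]^{\otimes n}\bigl(\bar\Phi\,\sigma^1_B\bigr)=0 .
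\]
Differentiating at $\theta=0$, we get
\[
 \E\Bigl\langle\bar\Phi\,\sigma^1_B\Bigl(\sum_{l=1}^n\sigma^l_B-n\sigma^{n+1}_B\Bigr)\Bigr\rangle=0 .
\]
The term $l=1$ vanishes, and the rest is \eqref{eq:GG} for $\psi(\tau)=\tau_B$. The difference of the two sides of \eqref{eq:GG} is the integral of $\psi$ against a finite signed measure on $\Sigma$. We have shown that its Fourier coefficients of even order vanish, so its symmetrization under $\tau\mapsto-\tau$ is zero. This proves (1).

Each $Q^A_{l,l'}$ is an even function of $\sigma^l\sigma^{l'}$. The array $Q^A$ is a limit of Gram arrays or of their entrywise squares, so it is positive semidefinite. By (1), the arrays $Q^A$ and $(Q^A+Q^B)/2$ satisfy \eqref{eq:GGarray}. This proves (2), and shows that $Q^A+Q^B$ is ultrametric too.

For (3), we use Panchenko's synchronization argument \cite{PanMulti}. Let $\zeta$ be the law of $(Q^A_{1,2},Q^B_{1,2})$, and suppose that its support contains $(u,v)$ and $(u',v')$ with $u<u'$ and $v>v'$. By (1) with $n=2$, the joint law of this pair and $(Q^A_{1,3},Q^B_{1,3})$ is at least $\frac12\zeta\otimes\zeta$. So, with positive probability, $Q^A_{1,2}<Q^A_{1,3}$ and $Q^B_{1,2}>Q^B_{1,3}$. On this event, ultrametricity forces $Q^A_{2,3}=Q^A_{1,2}$ and $Q^B_{2,3}=Q^B_{1,3}$. The entry $(2,3)$ of $Q^A+Q^B$ is then strictly smaller than the entries $(1,2)$ and $(1,3)$, a contradiction. \qed

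\section{Cavity functionals and hidden spins}
\label{sec:hidden}

For each finite $\Lambda$, fix a regular conditional law of $\Gamma^\Lambda$ given $\omega^\Lambda$, and use it to define
\[
 U^\Lambda(f,\psi)=\E\Bigl[\Gamma^\Lambda[f]^{\otimes n}\bigl(\Phi\,\psi(\sigma^1)\bigr)\Bigm|\omega^\Lambda\Bigr]
\]
for all local $f>0$ and $\psi$ at once. Let $\Delta^\Lambda$ be the difference between this functional and its analogue for $(\kappa',\Phi')$. For fixed $\omega^\Lambda$, it is linear in $\psi$ and does not change when $f$ is multiplied by a positive constant. It has two further properties.

First, $u\mapsto\Delta^\Lambda(e^u,\psi)$ is real analytic as $u$ ranges over the functions of a fixed finite set of spins. Indeed, if $u$ is complex with $\|\operatorname{Im}u\|_\infty<\pi/3$, then $|\Gamma^\Lambda(e^u)|\ge\frac12\Gamma^\Lambda(|e^u|)$. The integrand is thus holomorphic in $u$ and uniformly bounded.

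Second, the spins in $\Lambda$ can be summed out. Under $\Gamma^\Lambda$ they are uniform and independent of the other spins, and tail functions do not depend on them. Writing $\overline w$ for the sum of $w$ over these spins, we have
\begin{equation}
\label{eq:sumout}
 \Delta^\Lambda(w,\psi)=\Delta^\Lambda\bigl(\overline w,\ \overline{w\psi}/\overline w\bigr).
\end{equation}

We next record a local form of the universality of bipartite models.

\begin{lemma}
\label{lem:RBM}
Let $A$ be finite and $k=2^{|A|}$. The set of functions
\[
 c+\sum_{j=1}^k\log\cosh(b^j\cdot\sigma),\qquad c\in\R,\quad b^1,\ldots,b^k\in\R^A,
\]
has nonempty interior in the space of even functions on $\{\pm1\}^A$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the span of the constants and of the functions $\sigma_x\tanh(b\cdot\sigma)$ with $x\in A$ and $b\in\R^A$. Being finite dimensional, $\mathcal V$ contains the derivatives of these functions in $b$. Let $x\in B\subset A$ with $|B|$ even. Differentiating once in each $b_y$, $y\in B\setminus\{x\}$, at $b=0$ gives $\tanh^{(|B|-1)}(0)\,\sigma_B$. All odd-order derivatives of $\tanh$ at $0$ are nonzero, so $\mathcal V$ is the space of all even functions.

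Choose $k$ pairs $(x_j,b^j)$ whose functions, together with the constants, span $\mathcal V$. Since $\partial_{b_x}\log\cosh(b\cdot\sigma)=\sigma_x\tanh(b\cdot\sigma)$, the parametrization in the statement has a surjective differential at $(0,b^1,\ldots,b^k)$.
\end{proof}

Unless another graph is specified, \emph{connected} refers to nearest-neighbor adjacency.

\begin{definition}
Let $A$ and $\Lambda$ be disjoint finite sets, and let $k=2^{|A|}$. A \emph{circuit for $A$ in $\Lambda$} consists of pairwise disjoint connected sets $(V_x)_{x\in A}$ and $W_1,\ldots,W_k$ with
\[
 x\in V_x\subset\Lambda\cup\{x\},\qquad W_j\subset\Lambda,
\]
together with an edge $e(x,j)\in\Edges$ from $V_x$ to $W_j$ for each $x$ and $j$. Its \emph{edge set} $D\subset\Edges_\Lambda$ consists of the edges $e(x,j)$ and the nearest-neighbor edges inside each $V_x$ and each $W_j$.
\end{definition}

For $b\in\R^D$, write $w_b(\sigma)=\exp\sum_{e\in D}b_e\sigma_e$.

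\begin{lemma}
\label{lem:circuit}
Fix $\omega^\Lambda$, and let $D$ be the edge set of a circuit for $A$ in $\Lambda$. Suppose that $\Delta^\Lambda(w_b,\psi)=0$ for all $b\in\R^D$ and all local $\psi$. Then $\Delta^\Lambda(w,\psi)=0$ whenever $w$ is positive and even, and $w$ and $\psi$ depend only on the spins in $A\cup\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{eq:sumout}, we may assume that $w$ and $\psi$ depend only on the spins in $A$. Given $b^1,\ldots,b^k\in\R^A$, set $b_{e(x,j)}=b^j_x$, and set $b_e=t$ on the other edges of $D$. Then $\Delta^\Lambda(\overline{w_b},\psi)=0$ by \eqref{eq:sumout}.

As $t\to\infty$, the sum $\overline{w_b}$ is dominated by the configurations that are constant on each $V_x$ and each $W_j$. After multiplication by a constant depending on $t$, it converges to $\prod_j\cosh(b^j\cdot\sigma)$. By continuity and Lemma~\ref{lem:RBM}, the analytic map $u\mapsto\Delta^\Lambda(e^u,\psi)$ vanishes on a nonempty open set of even functions on $\{\pm1\}^A$. It therefore vanishes on all of them.
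\end{proof}

\subsection{Proof heuristics and outline of Theorem~\ref{thm:transfer}}
The hypothesis of the theorem holds for almost every disorder, and the couplings have full support. It therefore remains true after any finite redesign of the couplings, however unlikely that design is. By Lemma~\ref{lem:circuit}, what we need is a place for a circuit.

Under (UR), we put the hidden spins $W_j$ far away and reach them by long edges. This destroys a bounded number of distant sites, which has a vanishing effect on $U$.

Under (NN), wires must start next to the spins they read, and these spins may be surrounded by occupied sites. We instead remove a whole finite piece of the occupied cluster, attached to the rest along a set $A$. We run disjoint wires from $A$, through the freed sites and the vacant ones, to a large vacant box. The circuit in that box simulates both the removed piece and the tilt $f$. This requires the vacant sites to carry as many wires as the occupied ones, which is where $p\le1/2$ enters.

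\section{Metastate preliminaries}
\label{sec:prelim}

We write $\|\cdot\|$ for the total variation norm.

\begin{lemma}
\label{lem:tilt}
Let $\varepsilon\in(0,1]$, and let $\Gamma_0$ be a random probability measure on $\Sigma$, measurable with respect to a $\sigma$-field $\mathcal G$. Let $Y$ be a jointly measurable random function on $\Sigma$. Suppose that, given $\mathcal G$, each $Y(\sigma)$ is Gaussian with mean in $[-\varepsilon,\varepsilon]$ and variance at most $\varepsilon^2$. Then, for an absolute constant $C$,
\[
 \E\bigl[\|\Gamma_0[e^Y]-\Gamma_0\|\bigm|\mathcal G\bigr]\le C\varepsilon .
\]
\end{lemma}

\begin{proof}
The norm is at most $|\Gamma_0(e^Y)-1|+\Gamma_0(|e^Y-1|)\le2\Gamma_0(|e^Y-1|)$. Apply Fubini's theorem.
\end{proof}

\begin{lemma}
\label{lem:existence}
If $L_j\to\infty$ and $\beta_j\to\beta\in(0,\infty)$, then $(\kappa_{L_j,\beta_j})$ is tight and all its limit points are metastates at $\beta$.
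\end{lemma}

\begin{proof}
Tightness holds because the probability measures on $\Sigma$ form a compact space. Every limit is translation invariant and has the correct law of $\omega$.

Fix a finite $\Lambda$, and let $\Gamma_L^\Lambda$ be the torus Gibbs measure with the edges meeting $\Lambda$ deleted. Along a further subsequence, $(\omega,\Gamma_L,\Gamma_L^\Lambda)$ converges in law to some $(\omega,\Gamma,\Gamma^\Lambda)$. On any fixed finite set of spin and disorder coordinates, conditions (1) and (2) of Definition~\ref{def:metastate} hold for large $L$. They thus hold in the limit.

Let $\varepsilon\in(0,1]$, and choose a finite $D\subset\Edges_\Lambda$ with $\beta^2\sum_{e\in\Edges_\Lambda\setminus D}a_e^2<\varepsilon^2$. For large $j$, Lemma~\ref{lem:tilt} gives
\[
 \E\Bigl\|\Gamma_{L_j}-\Gamma^\Lambda_{L_j}\Bigl[\exp\Bigl(\beta_j\sum_{e\in D}J_e\sigma_e\Bigr)\Bigr]\Bigr\|\le C\varepsilon .
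\]
The norm is lower semicontinuous, so the bound passes to the limit. A second application of Lemma~\ref{lem:tilt} yields $\E\|\Gamma-\Gamma^\Lambda[e^{\beta H_\Lambda}]\|\le2C\varepsilon$. This proves condition (3).
\end{proof}

\section{Log-concavity and the proof of Proposition~\ref{prop:one}}
\label{sec:one}

Fix a metastate, and let $\pi$ be the law of $(\omega,\sigma^1)$. Let $\Lambda=\Lambda_r$, and let $\mu$ be the Gibbs measure on $\{\pm1\}^\Lambda$ with free boundary conditions. We compare two laws of the finite family
\[
 \bigl((\chi_x)_{x\in\Lambda},\ (g_e)_{e\subset\Lambda},\ (\sigma_x)_{x\in\Lambda}\bigr).
\]
The first is the marginal $\pi_r$ of $\pi$. The second, $P_r$, is obtained by drawing $\sigma$ from $\mu$, and does not depend on the metastate.

\subsection{Relative entropy}
Let $\Edges'$ be the set of edges with exactly one endpoint in $\Lambda$, and put $v_r=\beta^2\sum_{e\in\Edges'}a_e^2$. Since $\sum_xa(x)^2<\infty$, dominated convergence gives $v_r=o(|\Lambda|)$. By Definition~\ref{def:metastate}, $\Gamma=\Gamma_0[e^Y]$, where
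\[
 \Gamma_0=\Gamma^\Lambda\Bigl[\exp\Bigl(\beta\sum_{e\subset\Lambda}J_e\sigma_e\Bigr)\Bigr],
 \qquad Y=\beta\sum_{e\in\Edges'}J_e\sigma_e .
\]
The marginal of $\Gamma_0$ on $\Lambda$ is $\mu$. Given $(\Gamma_0,\chi)$, each $Y(\sigma)$ is a centered Gaussian variable of variance at most $v_r$. The data processing inequality and Jensen's inequality now give
\begin{equation}
\label{eq:KL}
 \KL(\pi_r\,|\,P_r)\le\E\KL(\Gamma\,|\,\Gamma_0)
 \le\E\log\Gamma_0(e^{2Y})-2\,\E\log\Gamma_0(e^Y)\le2v_r .
\end{equation}

\subsection{Concentration}
Change variables from $g_e$ to $y_e=g_e\sigma_e$, and write $J_e=c_eg_e$, where $c_e$ depends only on $\chi$. The partition function
\[
 Z(g)=\sum_{\tau\in\{\pm1\}^\Lambda}\exp\Bigl(\beta\sum_{e\subset\Lambda}c_eg_e\tau_e\Bigr)
\]
satisfies $Z(g)=Z(y)$. Hence, under $P_r$ and given $\chi$, the density of $(y,\sigma)$ is proportional to
\[
 \exp\Bigl(-\frac{|y|^2}2+\beta\sum_{e\subset\Lambda}c_ey_e-\log Z(y)\Bigr).
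\]
So $\sigma$ is uniform and independent of $y$. As $\log Z$ is convex, $y$ has a log-concave density with respect to the standard Gaussian measure. Every $1$-Lipschitz $F$ therefore satisfies $\E e^{\lambda(F(y)-\E F(y))}\le e^{\lambda^2/2}$ under this conditional law, by the Bakry--\'Emery criterion and Herbst's argument \cite[Chapter~5]{Ledoux}.

Let $\varphi(\omega,\sigma)$ be a bounded Lipschitz function of finitely many coordinates. Let $S_r$ be the sum of those translates of $\varphi$ that involve only sites and edges contained in $\Lambda$, and put $m_r(\chi)=\E_{P_r}[S_r\mid\chi]$. Below, $C$ depends only on $\varphi$.

For fixed $(\chi,\sigma)$, the sum $S_r$ is $C|\Lambda|^{1/2}$-Lipschitz in $y$. For fixed $(\chi,y)$, flipping one spin changes it by at most $C$. We apply the preceding bound in $y$, and then the bounded differences inequality in $\sigma$, to get
\begin{equation}
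\label{eq:conc}
 \E_{P_r}e^{\lambda(S_r-m_r(\chi))}\le e^{C\lambda^2|\Lambda|},\qquad\lambda\in\R .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:one}}
By the entropy inequality, \eqref{eq:KL} and \eqref{eq:conc}, every $\lambda>0$ satisfies
\[
 \lambda\,\E_\pi|S_r-m_r(\chi)|\le2v_r+\log2+C\lambda^2|\Lambda_r| .
\]
Divide by $\lambda|\Lambda_r|$, let $r\to\infty$, and then let $\lambda\to0$. This shows that $(S_r-m_r(\chi))/|\Lambda_r|\to0$ in $L^1(\pi)$.

By the ergodic theorem, $S_r/|\Lambda_r|$ converges in $L^1(\pi)$ to the conditional expectation of $\varphi$ given the invariant $\sigma$-field. This limit is thus an invariant function of $\chi$ alone, and so is constant. The functions $\varphi$ are dense in $L^1(\pi)$, so $\pi$ is ergodic. Finally, $\pi(\varphi)=\lim_r\E\,m_r(\chi)/|\Lambda_r|$ does not depend on the metastate. \qed

\section{Routing through the vacant sites}
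\label{sec:routing}

This section finds the room for the circuit under (NN). Let $\Occ$ be the set of occupied sites.

\begin{proposition}
\label{prop:routing}
Assume \textup{(NN)}. Almost surely, for every finite $B\subset\Z^d$, there are disjoint finite sets $A\subset\Occ$ and $\Lambda\subset\Z^d$ such that
\begin{enumerate}
\item $B\subset A\cup\Lambda$;
\item every edge that meets $\Lambda$ and has both endpoints in $\Occ$ is contained in $A\cup\Lambda$;
\item there is a circuit for $A$ in $\Lambda$.
\end{enumerate}
\end{proposition}

Since $p\le1/2$, we can color the sites black or white, independently and with equal probabilities, in such a way that all occupied sites are black. Both colors percolate, because $p_c(\Z^d)<1/2$ \cite{CR}, and each has a unique infinite cluster \cite{BK}. Deleting a fixed finite set from the black sites gives a law absolutely continuous with respect to the original one. Hence, almost surely, for every finite $K$, the black sites outside $K$ have exactly one infinite component $\Cb(K)$. Define $\Cw(K)$ likewise for white.

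We use Menger's theorem in the following form, which is valid in infinite graphs \cite[Sections~3.3 and~8.4]{Diestel}. If a smallest vertex set meeting all paths from $T'$ to $T$ has finite size $m$, then there are $m$ disjoint paths from $T'$ to $T$. Each of them meets $T'$ only at its first vertex and $T$ only at its last. A \emph{ray} is a one-sided infinite self-avoiding path, and $\partial S$ is the set of sites outside $S$ that have a neighbor in $S$.

\subsection{Sockets}

\begin{definition}
A \emph{white $(M,k)$-socket} is a box $S$ with a set $T\subset\partial S$ of $M$ sites such that
\begin{enumerate}
\item[(a)] $S\cup T$ is white and $\partial S\setminus T$ is black;
\item[(b)] there are $M$ disjoint white rays starting at the sites of $T$;
\item[(c)] $S$ contains pairwise disjoint connected sets $(S_t)_{t\in T}$ and $W_1,\ldots,W_k$, with each $S_t$ adjacent to $t$ and to every $W_j$.
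\end{enumerate}
Black sockets are defined by exchanging the colors.
\end{definition}

\begin{lemma}
\label{lem:socket}
Almost surely, for all $M$ and $k$, there are $(M,k)$-sockets of both colors arbitrarily far from the origin.
\end{lemma}

\begin{proof}
Let $N=2dM^{d-1}$. We first show that, with positive probability, $N$ disjoint white rays start in some fixed box. Suppose not. By Menger's theorem and K\"onig's lemma, for every box there is then almost surely a set of fewer than $N$ white sites that meets all white rays from the box. Choose $\varepsilon>0$ with $(1-\varepsilon)/2>p_c$, and delete each white site independently with probability $\varepsilon$. With probability at least $\varepsilon^N$, no remaining infinite white cluster meets the box. This is impossible for a large box, as the remaining sites form a supercritical percolation.

Take such a box $S=\{1,\ldots,s\}^d$ with $s\ge\max(k,2)$, and restart each ray at its last visit to $S\cup\partial S$. The new starting points lie in $\partial S$, and at least $M^{d-1}$ of them lie along the same face. One of the $d-1$ coordinates parallel to that face takes at least $M$ values on these points. By the symmetries of the box, there is therefore a deterministic set $T\subset\partial S\cap\{x_d=0\}$ of $M$ sites with distinct first coordinates for which the following event has positive probability: disjoint white rays start at the sites of $T$ and do not return to $S\cup\partial S$.

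This event is independent of the colors in $(S\cup\partial S)\setminus T$, so (a) and (b) hold together with positive probability. For (c), we use $d\ge3$ and take
\[
 S_t=\{x\in S:x_d=1,\ x_1=t_1\},\qquad W_j=\{x\in S:x_d=2,\ x_2=j\}.
\]
The lemma now follows from ergodicity and the symmetry between the colors.
\end{proof}

\subsection{A minimal cut between the two colors}
Call a finite set $B$ \emph{white-good} if there are a finite set $K$ and a circuit for $K$, in some finite set, such that $B$ and all the sets $V_x$ and $W_j$ of the circuit are disjoint from $\Cb(K)$. Define \emph{black-good} in the same way with $\Cw(K)$.

\begin{lemma}
\label{lem:good}
Almost surely, every finite set is white-good.
\end{lemma}

\begin{proof}
Fix a box $B$ and a large $L$, and put $M=|\Lambda_L|+1$. Choose a white $(M,2^M)$-socket $(S,T)$ and a black one $(S',T')$, with $S\cup\partial S$ and $S'\cup\partial S'$ disjoint from $\Lambda_L$.

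Let $G$ be the graph on $\Z^d$ in which two neighboring sites are joined if they have the same color or if both lie in $\Lambda_L$. A path in $G$ from $T'$ to $T$ changes color, so it enters $\Lambda_L$, necessarily through $\Lambda_L\setminus\Lambda_{L-1}$. Let $K$ be a smallest set meeting all such paths. Then
\begin{equation}
\label{eq:cut}
 |K|\le|\Lambda_L\setminus\Lambda_{L-1}|<M .
\end{equation}
The set $K$ misses one of the $M$ black rays from $T'$, so $\Cb(K)$ meets $T'$. Similarly, $\Cw(K)$ meets $T$. Consequently,
\begin{equation}
\label{eq:separate}
 \text{no path in $G\setminus K$ joins $\Cb(K)$ to $T$ or to $\Cw(K)$.}
\end{equation}

We claim that there is a circuit for $K$ avoiding $\Cb(K)$. Menger's theorem gives $|K|$ disjoint paths from $T'$ to $T$, each containing exactly one site of $K$. They do not enter $S$, since by (a) the only way into $S$ in $G$ is through $T$. For $x\in K$, let $V_x$ be the part of the corresponding path from $x$ to its endpoint $t\in T$, together with $S_t$. Take the first $2^{|K|}$ sets $W_j$ of the socket. By (c), these sets form a circuit for $K$. They avoid $\Cb(K)$, by \eqref{eq:separate} and because $S$ is white. The same argument with the black socket gives a circuit for $K$ avoiding $\Cw(K)$.

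A translate of $B$ contained in $\Lambda_L\setminus K$ is connected in $G\setminus K$. By \eqref{eq:separate}, it misses $\Cb(K)$ or $\Cw(K)$, so it is white-good or black-good. By \eqref{eq:cut}, this applies to all but a fraction $O(1/L)$ of the translates of $B$ in $\Lambda_L$.

The definition of goodness does not involve $L$. Taking expectations, using translation invariance and letting $L\to\infty$, we find
\[
 \Prob(B\text{ is white-good})+\Prob(B\text{ is black-good})\ge1 .
\]
The two probabilities are equal, so each is at least $1/2$. Subsets of white-good sets are white-good. Letting $B$ increase to $\Z^d$, we see that with probability at least $1/2$ every finite set is white-good. This event is translation invariant, and so has probability one.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:routing}}
Let $K$, $(V_x)$ and $(W_j)$ witness that $B$ is white-good, and put $A=K\cap\Occ$. The finite set
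\[
 X=\Bigl(B\cup\bigcup_{x\in A}V_x\cup\bigcup_jW_j\Bigr)\setminus A
\]
is disjoint from $\Cb(K)$. The set $\Occ\setminus A$ consists of black sites outside $K$, so its infinite components lie in $\Cb(K)$. Its components that meet $X$ are therefore finite. Let $\Lambda$ be the union of $X$ and these components.

Property (1) is clear. An occupied neighbor of an occupied site of $\Lambda$ lies either in $A$ or in the same component of $\Occ\setminus A$, which gives (2). The sets $(V_x)_{x\in A}$ and $W_1,\ldots,W_{2^{|A|}}$ give (3). \qed

\section{Proof of Theorem~\ref{thm:transfer}}
\label{sec:transfer}

Fix a positive even local $f$ and a local $\psi$, and let $B$ be a box containing the sites on which they depend.

\subsection{The nearest-neighbor model}
Assume (NN). For each finite $\Lambda$ the function $H_\Lambda$ is local, and conditions (2) and (3) of Definition~\ref{def:metastate} give
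\begin{equation}
\label{eq:refill}
 \Delta(f,\psi)=\Delta^\Lambda(fe^{\beta H_\Lambda},\psi)\qquad\text{almost surely.}
\end{equation}
In the same way, the hypothesis says that almost surely $\Delta^\Lambda(e^{\beta H_\Lambda},\psi')=0$ for all local $\psi'$. Here it suffices, by linearity, to consider countably many $\psi'$.

Let $D_\Lambda$ be the set of edges in $\Edges_\Lambda$ with both endpoints in $\Lambda\cup\Occ$. It depends only on $\omega^\Lambda$. With positive probability, independently of $\omega^\Lambda$ and $g$, all sites of $\Lambda$ are occupied, and then $H_\Lambda=\sum_{e\in D_\Lambda}g_e\sigma_e$. The Gaussian density is positive, so Fubini's theorem and continuity show that, for almost every $\omega^\Lambda$,
\begin{equation}
\label{eq:allb}
 \Delta^\Lambda(w_b,\psi')=0\qquad\text{for all $b\in\R^{D_\Lambda}$ and all local $\psi'$.}
\end{equation}

There are countably many finite sets, so \eqref{eq:refill} and \eqref{eq:allb} hold almost surely for all $\Lambda$ simultaneously. We may thus use them for the random sets $A$ and $\Lambda$ of Proposition~\ref{prop:routing}. Since $A\subset\Occ$, the edge set of the circuit is contained in $D_\Lambda$. By (1) and (2) of that proposition, $\psi$ and the even function $fe^{\beta H_\Lambda}$ depend only on the spins in $A\cup\Lambda$. Lemma~\ref{lem:circuit} shows that the right side of \eqref{eq:refill} vanishes.

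\subsection{Interactions of unbounded range}
Assume (UR). We begin with an approximate version of \eqref{eq:refill}. Let $\Lambda$ be finite, let $\varepsilon\in(0,1]$, and let $D\subset\Edges_\Lambda$ be a finite set with
\begin{equation}
\label{eq:tail}
 \beta^2\sum_{e\in\Edges_\Lambda\setminus D}a_e^2\le\varepsilon^2 .
\end{equation}
For $b\in\R^D$, consider the event
\[
 \Omega_b=\Bigl\{\sum_{e\in D}|\beta J_e-b_e|\le\varepsilon\Bigr\}.
\]
It has positive probability and is independent of $\omega^\Lambda$.

For a positive local $h$, the measure $\Gamma[h]$ is the tilt of $\Gamma^\Lambda[hw_b]$ by $e^Y$, where $Y=\beta H_\Lambda-\log w_b$. On $\Omega_b$, Lemma~\ref{lem:tilt} applies given $\Gamma^\Lambda$ and $(g_e)_{e\in D}$. Using it for both metastates, and then conditioning on $\omega$, we obtain for every local $\psi'$
\begin{equation}
\label{eq:approx}
 \E\Bigl[\bigl|\Delta(h,\psi')-\Delta^\Lambda(hw_b,\psi')\bigr|\Bigm|\Omega_b\Bigr]\le C\varepsilon .
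\end{equation}
The constant depends only on $n$ and on the supremum norms of $\Phi$, $\Phi'$ and $\psi'$.

First take $h=1$ and any finitely supported $b$ on $\Edges_\Lambda$, with $D$ containing its support. The hypothesis and \eqref{eq:approx} give $\E|\Delta^\Lambda(w_b,\psi')|\le C\varepsilon$ for every $\varepsilon$. By continuity and linearity, almost surely $\Delta^\Lambda(w_b,\psi')=0$ for all such $b$ and all local $\psi'$.

Next let $k=2^{|B|}$. Choose $s_1,\ldots,s_k$ in the support of $a$ so that $B,B+s_1,\ldots,B+s_k$ are disjoint, and put $\Lambda=\bigcup_j(B+s_j)$. The choices
\[
 V_x=\{x\},\qquad W_j=B+s_j,\qquad e(x,j)=\{x,x+s_j\}
\]
define a circuit for $B$ in $\Lambda$. By Lemma~\ref{lem:circuit}, $\Delta^\Lambda(f,\psi)=0$ almost surely.

It remains to restore the sites of $\Lambda$. Fix $\varepsilon$, and let $D$ consist of the edges in $\Edges_\Lambda$ of length at most $r$. Since $|\Lambda|=k|B|$, we can choose $r$ independently of the $s_j$ so that \eqref{eq:tail} holds. Then \eqref{eq:approx} with $h=f$ and $b=0$ gives
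\begin{equation}
\label{eq:last}
 \E\bigl[|\Delta(f,\psi)|\bigm|\Omega_0\bigr]\le C\varepsilon .
\end{equation}

As $a$ has infinite support, we can let $\min_j|s_j|\to\infty$. The size of $D$ stays bounded, so $\Prob(\Omega_0)$ stays bounded away from zero. Also, $D$ eventually avoids every fixed finite set of edges. Approximating $|\Delta(f,\psi)|$ in $L^1$ by functions of finitely many couplings, we see that the left side of \eqref{eq:last} converges to $\E|\Delta(f,\psi)|$. Since $\varepsilon$ is arbitrary, $\Delta(f,\psi)=0$ almost surely. \qed

\end{document}
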